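\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\as}{as}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The Laurent criterion and endomorphisms]
{The Laurent criterion and\\ endomorphisms of quantized algebras}
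\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the quantum analogue of the Dixmier conjecture for a large class of algebras that embed in quantum tori, including all finitely generated simple quantum upper cluster algebras. As an application, when $q$ is not a root of unity, every endomorphism of $U_q(\mathfrak g)$ is an automorphism or a character.
\end{abstract}

\maketitle

\section*{Introduction}

Dixmier asked in 1968 whether every endomorphism of the Weyl algebra is an automorphism \cite{Di}. Tsuchimoto \cite{Ts} and Belov-Kanel and Kontsevich \cite{BK} showed that this question, posed for all Weyl algebras, is equivalent to the Jacobian problem in all dimensions.

Quantized algebras tend to be more rigid than their classical limits. For automorphisms this has been confirmed many times, beginning with the work of Alev and Chamarie \cite{AlC}. Yakimov determined the automorphism group of $U_q^+(\fg)$ by a rigidity theorem for quantum tori \cite{Ya}. Ceken, Palmieri, Wang and Zhang treated skew polynomial rings and tensor products of quantum Weyl algebras by discriminants and reduction modulo primes \cite{CPWZ}. These methods use the inverse map from the start: an automorphism preserves the discriminant and permutes the normal elements, while an endomorphism need not.

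Much less is known about endomorphisms. Richard studied those of quantum tori \cite{Ri}, and Backelin those of quantized Weyl algebras at roots of unity \cite{Ba}. Kitchin and Launois proved the analogue of the Dixmier conjecture for simple quantum generalized Weyl algebras, including the simple minimal primitive factors of $U_q(\mathfrak{sl}_2)$, and for certain tensor powers \cite{KL1,KL2}. In their algebras the units generate a commutative subalgebra of half the dimension, and this pins down an endomorphism. In this paper we give a criterion that makes no assumption on units.

Let $k$ be a field of characteristic zero, and suppose that $q\in k^\times$ is not a root of unity. We write $C(A)$ for the center of an algebra $A$, and $Q(A)$ for the quotient division ring of an Ore domain. By a \emph{quantum torus} we mean an algebra $\T$ generated by $x_1^{\pm1},\dots,x_n^{\pm1}$ with relations $x_ix_j=q^{\lambda_{ij}}x_jx_i$, where $\lambda$ is a skew-symmetric integer matrix. A \emph{chart} of $A$ is a quantum torus $\T\supset A$ such that $C(\T)$ is a finite $C(A)$-module, and $A$ and $C(\T)$ generate $Q(\T)$ as a division ring. For example, $\T$ is a chart if $A$ is simple and $A\subset\T\subset Q(A)$. The criterion is the following.

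\begin{maintheorem}\label{thmA}
Let $A$ be a finitely generated domain in which every nonzero ideal contains a nonzero central element. Assume one of the following.
\begin{enumerate}
\item[(a)] $A$ is of PBW type and has a chart.
\item[(b)] $A$ is an intersection of charts contained in $Q(A)$, each of which has its generators $x_1,\dots,x_n$ in $A$.
\end{enumerate}
Then every endomorphism of $A$ that fixes $C(A)$ pointwise is an automorphism. In particular, if $A$ is simple, then every endomorphism of $A$ is an automorphism.
\end{maintheorem}

The term \emph{PBW type} is explained in Definition \ref{defPBW}, and the proof is in Section \ref{sec2}. Our main application is to the Drinfeld--Jimbo algebra $U_q(\fg)$, generated by $E_i$, $F_i$ and $K_i^{\pm1}$. Here nothing has to be assumed about the center.

\begin{maintheorem}\label{thmB}
Let $\fg$ be a finite-dimensional simple Lie algebra. Every algebra endomorphism of $U_q(\fg)$ is either an automorphism or one of the characters $E_i,F_i\mapsto0$, $K_i\mapsto\pm1$.
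\end{maintheorem}

To our knowledge this is new in every rank at least two. The proof, in Section \ref{sec4}, does not need a description of the automorphism group. The criterion also applies to two large families that arise in the study of quantum coordinate rings.

\begin{maintheorem}\label{thmC}
\begin{enumerate}
\item Every endomorphism of a finitely generated simple quantum upper cluster algebra is an automorphism.
\item Let $A$ be the localization of a CGL extension at its homogeneous prime elements, and suppose that the commutation scalars are powers of $q$. Every endomorphism of $A$ that fixes $C(A)$ pointwise is an automorphism.
\end{enumerate}
\end{maintheorem}

Part (2) covers localized quantum matrices, quantum Schubert cells and tensor products of quantum Weyl algebras. Behind these results is a commutative statement of Jacobian type.

\begin{maintheorem}\label{thmD}
Let $X$ be a smooth affine variety over $k$ containing a dense open torus with coordinates $z_1,\dots,z_n$. Suppose that $\omega=d\log z_1\wedge\dots\wedge d\log z_n$ extends to a nowhere vanishing form on $X$. Then every morphism $f\colon X\to X$ with $f^*\omega=\pm\omega$ is an automorphism.
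\end{maintheorem}

The proofs compare two rates of growth. A map of degree $d$ that preserves $\omega$ induces a $d$-sheeted, volume-preserving, piecewise linear map on the space of monomial valuations. Pulling back a suitable convex body multiplies both its volume and its affine surface area by $d$. The Laurent property keeps all iterated pullbacks convex, and the affine isoperimetric inequality then forces $d=1$. A second volume argument, over local fields, shows that the map is finite. We transfer these facts to $A$ by reducing to roots of unity.

Several ingredients come from earlier work. Reduction modulo primes is used as in \cite[Section 4.2]{CPWZ}, and so is the trace on a skew polynomial ring \cite[Lemma 2.7]{CPWZ}. That the reduced endomorphism preserves a Poisson bracket on the center is the idea of \cite{Ts,BK}. Monomial valuations are a standard invariant of a logarithmic volume form \cite{GHK}, and the comparison of volumes over local fields follows Batyrev \cite{Bt}. Embeddings of $U_q(\fg)$ in quantum tori appear in \cite{SS,Ip}; we construct one directly because we also need it to be birational. Our results say nothing about the classical Weyl algebras, and we do not treat multiplicatively independent parameters.

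Section \ref{sec1} contains the commutative results and the proof of Theorem \ref{thmD}. In Section \ref{sec2} we reduce to roots of unity and prove Theorem \ref{thmA}. Section \ref{sec3} deduces Theorem \ref{thmC} and gives examples, and Section \ref{sec4} proves Theorem \ref{thmB}.

\section{Volume-preserving endomorphisms of tori}\label{sec1}

In this section $\kappa$ is a field of characteristic $p\geq0$, and $F=\kappa(z_1,\dots,z_n)$. For $w\in\R^n$ and a nonzero Laurent polynomial $f=\sum c_mz^m$, put
\[
v_w(f)=\max\{\langle w,m\rangle\mid c_m\neq0\}.
\]
This is a convex function of $w$. It extends to $F$ by $v_w(f/g)=v_w(f)-v_w(g)$, and $-v_w$ is a valuation. We call $w$ \emph{generic} if its coordinates are linearly independent over $\Q$. In that case every nonzero $f\in F$ has a \emph{leading exponent} $m\in\Z^n$, with $v_w(f)=\langle w,m\rangle$. A valuation that is trivial on $\kappa$ and takes $\Q$-independent real values on the $z_i$ is of the form $-v_w$.

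\begin{definition}
\begin{enumerate}
\item A finitely generated subalgebra $R$ of $\kappa[z_1^{\pm1},\dots,z_n^{\pm1}]$ is \emph{full} if its field of fractions is $F$ and, for each $w\neq0$, some $f\in R$ has $v_w(f)>0$.
\item Let $\psi$ be a $\kappa$-algebra endomorphism of $F$, and put $y_i=\psi(z_i)$ and $d=[F:\psi(F)]$. We call $\psi$ \emph{unimodular} if
\[
\det\Big(\frac{z_j}{y_i}\frac{\partial y_i}{\partial z_j}\Big)=\pm1
\]
and either $p=0$ or $p>d+1$. We define $\Psi\colon\R^n\to\R^n$ by $\Psi(w)=(v_w(y_1),\dots,v_w(y_n))$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemcover}
Let $\psi$ be unimodular.
\begin{enumerate}
\item There is a finite fan on each cone of which $\Psi$ is given by a matrix in $GL_n(\Z)$. For generic $w$ we have $v_w\circ\psi=v_{\Psi(w)}$.
\item Every generic $w'$ has exactly $d$ preimages under $\Psi$, and they are generic.
\end{enumerate}
\end{lemma}

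\begin{proof}
We may assume that $\kappa$ is algebraically closed.

(1) Choose a finite fan such that the leading exponents of the $y_i$ are constant on each maximal cone. There $\Psi$ is given by the integer matrix $M$ whose rows are these exponents. Let $w$ be a generic point of the cone. The entries of the logarithmic Jacobian matrix differ from those of $M$ by elements with $v_w<0$, so $\det M=\pm1$ in $\kappa$. In particular $M$ is nonsingular. Thus distinct monomials in the $y_i$ have distinct leading exponents, and $v_w\circ\psi=v_{\Psi(w)}$. The ramification index of $v_w$ over $\psi(F)$ is $|\det M|$, and it is at most $d$. Since $p=0$ or $p>d+1$, we get $\det M=\pm1$ in $\Z$.

(2) By (1), the preimages of $w'$ are generic, and they are the $w$ for which $v_w$ extends the function $v'=v_{w'}\circ\psi^{-1}$ on $\psi(F)=\kappa(y_1,\dots,y_n)$. We claim that every extension of $v'$ to $F$ has this form.

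Let $\Gamma=\Q$ if $p=0$, and $\Gamma=\Z_{(p)}$ otherwise. Let $H\supset\psi(F)$ be the field of Hahn series in the $y_i$ with exponents in $\Gamma^n$, ordered by $w'$. It is henselian, its residue field is algebraically closed, and its value group is divisible by all primes other than $p$. By Ostrowski's lemma \cite{EP}, the degree of any finite extension of $H$ is a power of the characteristic exponent. As $p=0$ or $p>d$, the extension $F/\psi(F)$ is separable and $H$ contains its normal closure. So every extension of $v'$ is induced by an embedding $F\to H$ over $\psi(F)$.

The derivations $y_j\,\partial/\partial y_j$ act termwise on $H$, and by separability they agree on $F$ with the usual ones. The logarithmic Jacobian of the $z_i$ with respect to the $y_j$ is $\pm1$. Taking leading terms in $H$, we see that the leading exponents of $z_1,\dots,z_n$ are linearly independent. This proves the claim.

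By (1), each extension has ramification index $1$. It has residue degree $1$, and it has no defect because $p=0$ or $p>d$. Hence there are exactly $d$ extensions.
\end{proof}

Let $n\geq2$, and let $\mathcal B\subset\R^n$ be a convex body whose boundary is, up to a null set, a finite union of smooth hypersurfaces. Let $G$ be the Gauss curvature of $\partial\mathcal B$. The measure $G^{1/(n+1)}dS$ is invariant under affine maps of determinant $\pm1$, and its total mass $\as(\mathcal B)$ is the \emph{affine surface area} \cite[Section 10.5]{Sc}. The affine isoperimetric inequality states that
\begin{equation}\label{eqaff}
\as(\mathcal B)\leq c_n\vol(\mathcal B)^{(n-1)/(n+1)}.
\end{equation}
We do not need the best constant, so here is a short proof. By John's theorem, a volume-preserving affine map moves $\mathcal B$ into a ball of radius at most a constant times $\vol(\mathcal B)^{1/n}$. The area of $\partial\mathcal B$ is then at most a constant times $\vol(\mathcal B)^{(n-1)/n}$. The integral of $G$ is at most the area of the unit sphere. H\"older's inequality gives \eqref{eqaff}.

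\begin{theorem}\label{thmbir}
Let $R$ be full and let $\psi$ be unimodular. If $\psi(R)\subset R$, then $\psi$ is an automorphism of $F$.
\end{theorem}

\begin{proof}
By adjoining an invertible variable fixed by $\psi$, we may assume that $n\geq2$. Fix a generic $w_0$. The leading exponents at $w_0$ of the elements of $R$ span $\R^n$, and some $f_0\in R$ has $v_{w_0}(f_0)>0$. Multiplying by powers of $f_0$, we see that the elements with $v_{w_0}>0$ already have leading exponents that span $\R^n$. Choose a finite generating set $V$ of $R$ that contains such a spanning family. For $j\geq0$ put
\[
N_j(w)=\Big(\sum_{f\in V}\max\{v_w(\psi^j(f)),0\}^2\Big)^{1/2},
\qquad \mathcal B_j=\{w\mid N_j(w)\leq1\}.
\]
Each $\psi^j(f)$ is a Laurent polynomial, so $N_j$ is convex. Since $R$ is full, $N_0(w)>0$ for $w\neq0$. By Lemma \ref{lemcover}(1) and continuity, $N_j=N_0\circ\Psi^j$. Hence $\mathcal B_j=(\Psi^j)^{-1}(\mathcal B_0)$ is a compact convex body, and its boundary is made of finitely many pieces of smooth quadrics or hyperplanes. Near the ray through $w_0$, the function $N_0^2$ is a positive definite quadratic form. So $\partial\mathcal B_0$ contains an open piece of an ellipsoid, and $\as(\mathcal B_0)>0$.

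The map $\Psi^j$ is given by matrices in $GL_n(\Z)$ on the cones of a finite fan. It is $d^j$-to-one outside a countable union of hyperplanes through the origin, and such a union is null both in $\R^n$ and in $\partial\mathcal B_0$. Therefore
\[
\vol(\mathcal B_j)=d^j\vol(\mathcal B_0),\qquad \as(\mathcal B_j)=d^j\as(\mathcal B_0).
\]
By \eqref{eqaff}, the numbers $d^{2j/(n+1)}$ are bounded. Thus $d=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The coordinate ring $R$ of $X$ is full. Otherwise the rational polyhedral cone of all $w$ with $v_w\leq0$ on $R$ contains a nonzero integer vector. The corresponding toric divisor has a center on $X$, and $\omega$ has a pole along it. This is impossible for a regular form on a smooth variety.

Since $f^*\omega=\pm\omega$, the map $f$ is \'etale and $f^*$ is unimodular. By Theorem \ref{thmbir}, $f$ is birational, so it is an open immersion by Zariski's main theorem. An injective endomorphism of a variety is surjective \cite{Ax}.
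\end{proof}

The centers that arise in Section \ref{sec2} may be singular, so we need a replacement for the last step. Let $E=\kappa'((t))$, where $\kappa'$ is a finite field, and let $\mathcal O$ be its ring of integers. Normalize by $|t|=|\kappa'|^{-1}$, and give $\mathcal O^n$ measure $1$. Let $\mu$ be the Haar measure on $(E^\times)^n$ that agrees with this measure on $(\mathcal O^\times)^n$.

\begin{lemma}\label{lemfinite}
Suppose that $\kappa\subset\kappa'$ and that $R$ is full. Then the set
\[
S=\{x\in(E^\times)^n\mid |f(x)|\leq1\text{ for all }f\in R\}
\]
has finite measure.
\end{lemma}

\begin{proof}
Let $g\neq0$ be a polynomial over $E$ of degree at most $\delta$ in each variable, and let $\|g\|$ be the largest absolute value of its coefficients. For $0<\epsilon\leq1$ we claim that
\begin{equation}\label{eqsub}
\{u\in\mathcal O^n\mid |g(u)|\leq\epsilon\|g\|\}\quad\text{has measure at most}\quad n\delta\,\epsilon^{1/(n\delta)}.
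\end{equation}
If $n=1$, then $|g(u)|=\|g\|\prod|u-\alpha|$, the product being over the roots with $|\alpha|\leq1$. So the set is covered by $\delta$ balls of radius $\epsilon^{1/\delta}$. In general write $g=\sum g_i(u')u_n^i$ and choose $i$ with $\|g_i\|=\|g\|$. Use induction where $|g_i(u')|\leq\epsilon^{(n-1)/n}\|g\|$, and the case $n=1$ elsewhere. This proves \eqref{eqsub}.

Let $V$ be a finite generating set of $R$. By fullness and compactness, $\max_{f\in V}v_w(f)\geq c|w|$ for some $c>0$. The group $(E^\times)^n$ is the union of the cosets $t^{-w}(\mathcal O^\times)^n$ with $w\in\Z^n$. After multiplication by a monomial in $u$, the function $f(t^{-w}u)$ is a polynomial in $u$ of bounded degree and of norm $|t|^{-v_w(f)}$. By \eqref{eqsub}, $S$ meets the coset in a set of measure at most $n\delta\,|t|^{c|w|/(n\delta)}$, with $\delta$ independent of $w$. The sum over $w$ converges.
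\end{proof}

\begin{theorem}\label{thmint}
In the situation of Theorem \ref{thmbir}, suppose that $\kappa$ is finite. Then $R$ is integral over $\psi(R)$.
\end{theorem}

\begin{proof}
Suppose that $r\in R$ is not integral over $\psi(R)$. Then $r^{-1}$ is not a unit in $R'=\psi(R)[r^{-1}]$, so it vanishes at a closed point of $\Spec R'$. By Theorem \ref{thmbir}, the field of fractions of $R'$ is $F$. Choose an irreducible curve through that point which meets a dense open set common to $\Spec R'$ and the torus. Completing its normalization, we obtain a field $E$ as above and a point $x\in(E^\times)^n$ with
\[
|\psi(f)(x)|\leq1\quad\text{for all }f\in R,\qquad |r(x)|>1.
\]

Let $S'$ be defined like $S$, with $\psi(R)$ in place of $R$. Then $S\subset S'$. The set $S'\setminus S$ is open and contains $x$, so $\mu(S')>\mu(S)$ by Lemma \ref{lemfinite}. On the other hand, the birational map defined by $\psi$ is an analytic bijection between the complements of two null sets, and there it carries $S'$ to $S$. Its logarithmic Jacobian is $\pm1$, so it preserves $\mu$ by the change of variables formula \cite[Section 7.4]{Ig}. Thus $\mu(S')=\mu(S)$, a contradiction.
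\end{proof}

\section{Reduction to roots of unity and the criterion}\label{sec2}

We first define the class of algebras in Theorem \ref{thmA}(a).

\begin{definition}\label{defPBW}
An algebra $A$ is \emph{of PBW type} if it has generators $a_1,\dots,a_s$ with the following properties.
\begin{enumerate}
\item There is a monomial well-ordering of $\N^s$ such that, for $i<j$ and some $c_{ij}\in k^\times$, the element $a_ja_i-c_{ij}a_ia_j$ is a linear combination of ordered monomials smaller than $a_ia_j$.
\item For every sufficiently large finitely generated subring $O\subset k$, the $O$-algebra $A_O$ generated by the $a_i$ is a domain modulo each maximal ideal of $O$.
\end{enumerate}
\end{definition}

The ordered monomials are not required to be independent, so the inverse of a generator may be listed as another generator.

\begin{lemma}\label{lemPBW}
Let $A$ be of PBW type and let $O$ be sufficiently large. For every right ideal $I$ of $A_O$, the $O$-module $A_O/I$ becomes free after inverting a nonzero element of $O$. For every maximal ideal $\fm$ of $O$, the ring $A_O/\fm A_O$ is noetherian.
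\end{lemma}

\begin{proof}
We assume that $O$ contains the coefficients of the relations and the $c_{ij}^{-1}$. Then the ordered monomials span $A_O$. Consider the exponents $m$ for which $I$ contains an element $ca^m+(\text{smaller monomials})$ with $0\neq c\in O$. They form a set stable under adding $\N^s$. By Dickson's lemma it has finitely many minimal elements. After inverting the corresponding coefficients $c$, the remaining monomials form a basis of the quotient. The same argument over $O/\fm$, on either side, gives the ascending chain conditions.
\end{proof}

For the rest of this section, $A$ satisfies the hypotheses of Theorem \ref{thmA}, $\T$ is one of the charts mentioned there, and $\phi$ is an endomorphism of $A$ fixing $Z=C(A)$. Put
\[
C=C(\T),\qquad B=AC,\qquad D=Q(\T),
\]
and let $Z_0\subset C_0$ be the fields of fractions of $Z\subset C$. Both $A$ and $B$ are domains of finite Gelfand--Kirillov dimension, hence Ore domains, and $Q(B)=D$. After a monomial change of generators we have $\lambda=\operatorname{diag}(\lambda',0)$ with $\det\lambda'\neq0$. Then $C$ is the Laurent polynomial ring in the last generators. We define $v_w$ and leading exponents on $\T$ and $D$ as in Section \ref{sec1}.

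\begin{lemma}\label{lemchart}
\begin{enumerate}
\item $D=Q(A)\otimes_{Z_0}C_0$, and $\phi$ extends to an endomorphism of $D$ that fixes $C$ and preserves $B$.
\item For every $w\neq0$, each generating set of $B$ contains an element $b$ with $v_w(b)>0$.
\item Put $y_i=\phi(x_i)$. For generic $w$, the leading exponents of $y_1,\dots,y_n$ form a basis of $\Z^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every nonzero ideal meets $Z$. So $\phi$ is injective and $AZ_0$ is simple, and both $AZ_0$ and $Q(A)$ have center $Z_0$. It follows that $AZ_0\otimes_{Z_0}C_0$ and $Q(A)\otimes_{Z_0}C_0$ are simple, and hence embed in $D$. The second is a domain of finite dimension over $Q(A)$, so it is a division ring, and it equals $D$. The extension of $\phi$ is $\phi\otimes1$.

(2) Suppose that $v_w\leq0$ on $B$. The central monomials are units of $B$, so $v_w$ vanishes on $C_0^\times$. Thus $v_w\leq0$ on the simple ring $BC_0$. The elements with $v_w<0$ form a proper ideal, which must be zero. So $v_w$ vanishes on $D^\times$, and $w=0$.

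(3) Let $M$ be the matrix whose rows are the leading exponents. Since $y_iy_j=q^{\lambda_{ij}}y_jy_i$ and $q$ is not a root of unity, $M\lambda M^T=\lambda$. The rows belonging to the central generators are the standard ones. So the remaining diagonal block $M'$ satisfies $M'\lambda'M'^T=\lambda'$, and $\det M=\pm1$.
\end{proof}

We now choose a ring of coefficients. Fix finitely many generators of $A$. In case (a) take those of Definition \ref{defPBW}, and in case (b) include the given generators of the chart. Together with the central $x_i^{\pm1}$ they generate $B$. Write $x_i=b_i^{-1}c_i$ with $b_i,c_i\in B$, so that $y_i=\phi(b_i)^{-1}\phi(c_i)$.

Let $O\subset k$ be a finitely generated subring, smooth over $\Z$, and let $A_O\subset B_O$ be the $O$-algebras generated by the chosen generators. We take $O$ so large that the following hold:
\begin{itemize}
\item $q$ and $\det\lambda'$ are units in $O$;
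\item the nonzero coefficients in $\T$ of the generators and of $b_i$, $c_i$, $\phi(b_i)$, $\phi(c_i)$ are units in $O$;
\item $b_i,c_i\in B_O$, $\phi(A_O)\subset A_O$, and $B_O$ is a finite left $A_O$-module.
\end{itemize}
We shall enlarge $O$ finitely many more times. Everything below holds for every maximal ideal $\fm$ of $O$.

Let $\kappa=O/\fm$, a finite field of characteristic $p$. The completion of $O$ at $\fm$ is a power series ring over the Witt ring $W(\kappa)$. Evaluating the variables in $pW(\kappa)$, away from countably many hypersurfaces, embeds $O$ in $W(\kappa)$. This gives a discrete valuation $\nu$ on the field of fractions $k_0$ of $O$, with uniformizer $p$ and residue field $\kappa$. Let $D_0\subset D$ be the division ring generated by $k_0$ and the $x_i$. Extend $\nu$ to $D_0$ by giving a Laurent polynomial the least valuation of its coefficients. The residue division ring is $\bar D=Q(\bar\T)$, where $\bar\T$ has the same relations as $\T$ over $\kappa$. Let $\bar A\subset\bar B\subset\bar\T$ be the images of $A_O$ and $B_O$. Then $Q(\bar B)=\bar D$.

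Let $\ell$ be the order of $q$ in $\kappa^\times$. The center of $\bar\T$ is spanned by the monomials with exponents in the lattice
\[
L=\{m\in\Z^n\mid \lambda m\equiv0\pmod\ell\}\supset\ell\Z^n.
\]
It is a Laurent polynomial ring in $n$ variables, and its field of fractions $F$ is the center of $\bar D$. We have $[\bar D:F]=[\Z^n:L]=N^2$, where $N$ is prime to $p$. The reduced trace $\trd$ multiplies central monomials by $N$ and kills the other monomials.

\begin{lemma}\label{lemdeg}
The map $\phi$ induces an endomorphism $\bar\phi$ of $\bar D$ that preserves $\bar A$, $\bar B$ and $F$, and $\bar D=\bar\phi(\bar D)F$. The degree $d=[F:\bar\phi(F)]$ is bounded independently of $O$ and $\fm$.
\end{lemma}

\begin{proof}
We have $\nu(y_i)=0$, and the residue $\bar y_i$ has the same leading exponents as $y_i$. By Lemma \ref{lemchart}(3), the monomials in the $\bar y_i$ are linearly independent over $\kappa$. Hence $\nu\circ\phi=\nu$ on $D_0$, and $\bar\phi$ is defined.

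The $F$-algebra $\bar\phi(\bar D)F$ contains a copy of $\bar D$, so it has PI degree $N$ and equals $\bar D$. Therefore $\bar\phi(F)$ is central, and $d=[\bar D:\bar\phi(\bar D)]$.

Fix a generic $w$. Among the $\phi(b_i)$ and $\phi(c_i)$ choose $g_1,\dots,g_n$ with linearly independent leading exponents. Let $\Pi$ be the Minkowski sum of the convex hulls of the sets $\{0\}\cup\operatorname{supp}g_i$. Take a left basis $u_1,\dots,u_d$ of $\bar D$ over $\bar\phi(\bar D)$ that lies in $\bar\T$. The $ds^n$ elements
\[
\bar g_1^{e_1}\cdots\bar g_n^{e_n}u_j\qquad(0\leq e_i<s,\ 1\leq j\leq d)
\]
are linearly independent over $\kappa$. Their supports lie within a bounded distance of $s\Pi$. Letting $s\to\infty$ gives $d\leq\vol(\Pi)$.
\end{proof}

After inverting finitely many primes in $O$, we may assume that $p>d+1$ for all $\fm$. Let $\psi$ be the restriction of $\bar\phi$ to $F$.

\begin{lemma}\label{lemjac}
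The endomorphism $\psi$ is unimodular.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the valuation ring of $D_0$. Put $\hbar=q^\ell-1$ and $h=\nu(\hbar)\geq1$. The elements $X_i=\bar x_i^{\ell}$ and $Y_i=\bar y_i^{\ell}=\psi(X_i)$ are central in $\bar D$. So the inner automorphism $\Ad(y_i^\ell)$ of $\mathcal V$ is the identity modulo $p$.

We claim that it is the identity modulo $p^h$. Suppose that it is the identity modulo $p^r$, where $1\leq r<h$. Then $(\Ad(y_i^\ell)-1)/p^r$ induces a $\kappa$-derivation of $\bar D$. This derivation kills every $\bar y_j$, since $\Ad(y_i^\ell)y_j=q^{\ell\lambda_{ij}}y_j$. So it vanishes on $\bar\phi(\bar D)$. As $F/\psi(F)$ is separable, it vanishes on $F$, and hence on $\bar D=\bar\phi(\bar D)F$. Thus $\Ad(y_i^\ell)$ is the identity modulo $p^{r+1}$, and the claim follows.

Consequently $(\Ad(y_i^\ell)-1)/\hbar$ induces a derivation $\delta_i$ of $\bar D$, with $\delta_i(\bar y_j)=\lambda_{ij}\bar y_j$. Likewise $(\Ad(x_i^\ell)-1)/\hbar$ induces a derivation $\partial_i$, with $\partial_i(\bar x_j)=\lambda_{ij}\bar x_j$. Expand the mutually inverse elements $x_i^\ell y_j^\ell x_i^{-\ell}y_j^{-\ell}$ and $y_j^\ell x_i^\ell y_j^{-\ell}x_i^{-\ell}$ to first order in $\hbar$. We obtain
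\begin{equation}\label{eqrec}
\partial_i(Y_j)/Y_j=-\delta_j(X_i)/X_i.
\end{equation}

The $X_i$ form a separating transcendence basis of $F$, and so do the $Y_i$. Let $J$ be the invertible matrix with entries $\partial\log Y_i/\partial\log X_j$. By the chain rule, \eqref{eqrec} says that $\ell\lambda J^T=\ell J^{-1}\lambda$. Hence $J\lambda J^T=\lambda$. The central generators are fixed by $\phi$, and $p\nmid\det\lambda'$, so $\det J=\pm1$ as in Lemma \ref{lemchart}(3). Finally, $[L:\ell\Z^n]$ is prime to $p$. So the determinant is the same in the coordinates given by a basis of $L$.
\end{proof}

\begin{proposition}\label{propred}
The map $\bar\phi$ is an automorphism of $\bar D$. In case \textup{(a)} we have $\bar\phi(\bar A)=\bar A$, and in case \textup{(b)} we have $\bar\phi^{-1}(\bar A)\subset\bar\T$.
\end{proposition}

\begin{proof}
Let $R\subset C(\bar\T)$ be the $\kappa$-algebra generated by the coefficients of the reduced characteristic polynomials of the elements of $\bar B$. It is finitely generated, and $R\bar B$ and $\bar B$ share a nonzero ideal \cite[Section 13.9]{MR}. The field of fractions of $R$ is $F$, and $\psi(R)\subset R$.

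For nonzero $b\in\bar B$, the vertices of the Newton polytope of $b^\ell$ lie in $L$. Hence $v_w(\trd(b^\ell))=\ell v_w(b)$ for all $w$. The generators of $B$ keep their supports modulo $\fm$, so $R$ is full by Lemma \ref{lemchart}(2). By Lemma \ref{lemjac} and Theorems \ref{thmbir} and \ref{thmint}, $\psi$ is an automorphism of $F$ and $R$ is integral over $\psi(R)$. Therefore $\bar\phi$ is an automorphism of $\bar D$. If $\tilde R\subset C(\bar\T)$ is the normalization of $R$, then
\begin{equation}\label{eqtr}
\trd\big(\bar\phi^{-j}(\bar B)\big)\subset\psi^{-j}(R)\subset\tilde R\qquad\text{for all }j\geq0.
\end{equation}
Note also that each ring $\bar\phi^{-j}(\bar B)$ contains $\bar B$.

In case (b), $\bar B$ contains a monomial $x^m$ from every coset of $L$. Let $u\in\bar\phi^{-1}(\bar A)$. By \eqref{eqtr}, $\trd(ux^m)\in C(\bar\T)$ for all these monomials. Expanding $u$ in an $F$-basis of monomials, we conclude that $u\in\bar\T$.

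In case (a), choose an $F$-basis $e_1,\dots,e_{N^2}$ of $\bar D$ in $\bar B$. Its discriminant $\Delta=\det(\trd(e_ie_j))$ is nonzero. By \eqref{eqtr} and Cramer's rule,
\[
\Delta\,\bar\phi^{-j}(\bar B)\subset\sum_i\tilde Re_i\qquad\text{for all }j.
\]
Now $\tilde R$ is finite over $R$, and $R\bar B$ shares a nonzero ideal with $\bar B$. So there is a nonzero $c\in F$, independent of $j$, with $c\,\bar\phi^{-j}(\bar B)\subset\bar B$. The ring $\bar A$ is noetherian by Lemma \ref{lemPBW}, and $\bar B$ is a finite left $\bar A$-module. Hence the ascending chain of left $\bar A$-modules $\bar\phi^{-j}(\bar A)$ stabilizes. This gives $\bar\phi(\bar A)=\bar A$.
\end{proof}

It remains to return to characteristic zero.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $a$ be one of the chosen generators of $A$. By Proposition \ref{propred}, for every $\fm$ there is $\bar u\in\bar\T$ with $\bar\phi(\bar u)=\bar a$.

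We first bound the support of $\bar u$. The map $\Psi(w)=(v_w(y_i))_i$ is unchanged by reduction modulo $\fm$, and it is the map attached to $\psi$ in Section \ref{sec1}. By Lemma \ref{lemcover}, every generic $w'$ equals $\Psi(w)$ for some generic $w$, and $|w|\leq c|w'|$ with $c$ depending only on $\Psi$. By Lemma \ref{lemchart}(3),
\[
v_{w'}(\bar u)=v_w(\bar\phi(\bar u))=v_w(\bar a)\leq c'|w'|,
\]
where $c'$ is independent of $O$ and $\fm$. So the support of $\bar u$ lies in a fixed finite set $\Sigma\subset\Z^n$.

Suppose that $a$ is not in the span of the monomials $y^m$ with $m\in\Sigma$. Then $a$ and these monomials are linearly independent over $k$. Multiply them by a common left denominator, and enlarge $O$ so that this denominator and a suitable minor of the coefficient matrix survive modulo every $\fm$. The elements then stay independent modulo $\fm$, a contradiction. Hence $a\in\phi(\T)$, and so $A\subset\phi(\T)$. In particular $\phi$ is an automorphism of $D$, and $\phi^{-1}(A)\subset\T$.

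In case (b) this holds for each of the given charts. So $\phi^{-1}(A)\subset A$, as required.

Assume (a). Since $\phi\otimes1$ is onto $D=Q(A)\otimes_{Z_0}C_0$, the map $\phi$ is onto $Q(A)$. Write $\phi^{-1}(a)=b^{-1}c$ with $b,c\in A$, so that $\phi(b)a=\phi(c)$. By Lemma \ref{lemPBW}, we may enlarge $O$ so that $b,c\in A_O$ and both $A_O$ and $A_O/bA_O$ are free over $O$.

We claim that $A_O/\fm A_O\to\bar A$ is an isomorphism. Its source is a domain, of Gelfand--Kirillov dimension at most $n$ by freeness. Its target has dimension $n$, because $\bar B$ is finite over $\bar A$ and contains $n$ elements with independent leading exponents. A proper factor of a domain of finite Gelfand--Kirillov dimension has smaller dimension, so the claim follows.

By Proposition \ref{propred} we have $\bar u\in\bar A$, and $\bar b\bar u=\bar c$. So the image of $c$ in the free module $A_O/bA_O$ vanishes modulo every maximal ideal of $O$. The Jacobson radical of $O$ is zero, so $c\in bA$. Thus $\phi^{-1}(a)\in A$, and $\phi$ is an automorphism.

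Finally, if $A$ is simple, then $C(A)$ is a subfield of $\T$ containing $k$. The units of $\T$ are scalar multiples of monomials, so $C(A)=k$, and every endomorphism fixes it.
\end{proof}

\section{Quantum cluster algebras and quantum nilpotent algebras}\label{sec3}

We use the definition of a quantum upper cluster algebra in \cite{BZ}, with the frozen variables inverted and with our $q$ in the role of $q^{1/2}$. We refer to \cite{LLR,GY} for CGL extensions, which are also called quantum nilpotent algebras.

\begin{proof}[Proof of Theorem \ref{thmC}]
(1) A quantum upper cluster algebra $A$ is the intersection of the quantum tori of its seeds. By the quantum Laurent phenomenon \cite{BZ}, the generators of these tori lie in $A$. If $A$ is simple, then the center of $Q(A)$ equals $C(A)=k$. So each of these tori is a chart, and Theorem \ref{thmA}(b) applies.

(2) Let $R=k[a_1][a_2;\sigma_2,\delta_2]\cdots[a_n;\sigma_n,\delta_n]$ be the CGL extension, and let $H$ be the torus acting on it. By \cite[Section 4]{GY}, there are $H$-eigenvectors $x_1,\dots,x_n\in R$ that generate a quantum torus $\T$ with $R\subset\T\subset Q(R)$. Their commutation scalars are products of those of $R$. Up to scalars, the homogeneous prime elements are among the $x_i$. Their product $s$ commutes with each $a_i$ up to a scalar, and $A=R[s^{-1}]\subset\T$.

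Every nonzero $H$-prime ideal of $R$ contains a homogeneous prime element \cite{LLR}. So $A$ has no proper nonzero $H$-stable ideals, and hence each ideal of $A$ is generated by central elements \cite[Chapter II.3]{BG}. If $z$ is a central monomial of $\T$, then $\{a\in A\mid za\in A\}$ is a nonzero $H$-stable ideal, so $z\in A$. Thus $C(\T)=C(A)$, and $\T$ is a chart.

The generators $a_1,\dots,a_n,s^{-1}$ satisfy Definition \ref{defPBW}(1) for a lexicographic ordering. For large $O$, each reduction of $A_O$ is an iterated Ore extension of a field, localized at a nonzero normal element. It is therefore a domain, and Theorem \ref{thmA}(a) applies.
\end{proof}

\begin{example}
\begin{enumerate}
\item For nonzero integers $e_1,\dots,e_m$, consider the tensor product of the quantum Weyl algebras $k\langle u_i,v_i\rangle/(v_iu_i-q^{e_i}u_iv_i-1)$. Invert the normal elements $v_iu_i-u_iv_i$. The resulting algebra has center $k$, so all of its endomorphisms are automorphisms by Theorem \ref{thmC}(2).
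\item Let $A$ be a quantum generalized Weyl algebra, generated over $k[h^{\pm1}]$ by $u$ and $v$ with $uh=qhu$, $vh=q^{-1}hv$, $vu=f(h)\neq0$ and $uv=f(qh)$. It is the intersection of the quantum tori generated by $h,u$ and by $h,v$. So Theorem \ref{thmA}(b) recovers, in characteristic zero, the theorem of \cite{KL1} for simple $A$. The class of simple algebras in Theorem \ref{thmA}(b) is closed under tensor products, so these are covered as well.
\item The hypotheses of Theorem \ref{thmA} are needed. The quantum plane has the injective endomorphism $x\mapsto x$, $y\mapsto xy$, which is not onto. Its quotient division ring is simple, but is isomorphic to proper subrings of finite index \cite{Fr}. A quantum torus with a central generator $z$ has the endomorphism $z\mapsto z^2$.
\end{enumerate}
\end{example}

\section{Quantized enveloping algebras}\label{sec4}

Let $U=U_q(\fg)$ and $Z=C(U)$. We follow the conventions of \cite{Ja}. The Cartan part $U^0$ has basis $K_\mu$, where $\mu$ runs over the root lattice $\mathsf Q$. The weight lattice is $\mathsf P$, and $\rho$ is half the sum of the positive roots. We use the following standard facts, which hold whenever $q$ is not a root of unity; see \cite[Chapters 5 and 6]{Ja} and \cite{VY}.
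\begin{itemize}
\item Finite-dimensional modules are semisimple and are determined by their characters. There are finitely many of each dimension.
\item The finite-dimensional simple modules of type $1$ separate the elements of $U$.
\item The Harish-Chandra map $Z\to U^0$ is injective, and $U^0$ is finite over its image.
\end{itemize}
By \cite{DK}, the root vectors and the $K_i^{\pm1}$ satisfy straightening relations, and the associated graded ring is a skew polynomial ring with the $K_i$ inverted. This holds over every sufficiently large ring of coefficients. So $U$ is a domain of PBW type, and its units are the nonzero scalar multiples of the $K_\mu$.

Our first lemma reduces Theorem \ref{thmB} to endomorphisms that fix the center. For automorphisms, the induced actions on $U^0$ and $Z$ are studied in \cite{Wa}.

\begin{lemma}\label{lempower}
Let $\phi$ be an endomorphism of $U$ that is not one of the characters in Theorem \textup{\ref{thmB}}. Then some power of $\phi$ fixes $Z$ pointwise.
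\end{lemma}

\begin{proof}
Suppose that $\phi(E_i)=0$ or $\phi(F_i)=0$ for some $i$. Then $\phi(K_i)=\pm1$, so $\phi$ kills $E_j$ and $F_j$ whenever $(\alpha_i,\alpha_j)\neq0$. As the Dynkin diagram is connected, $\phi$ is one of the excluded characters. Hence all $\phi(E_i)$ are nonzero.

Write $\phi(K_\mu)=\chi(\mu)K_{g\mu}$ with $g\in\End(\mathsf Q)$. Let $\beta_i\in\mathsf Q$ be the weight of a nonzero component of $\phi(E_i)$. Then $(g\mu,\beta_i)=(\mu,\alpha_i)$ for all $\mu$ and $i$. Taking determinants gives $\det g=\pm1$. So $\phi$ restricts to an automorphism $\theta$ of $U^0$.

Let $V$ be the simple module whose weights are the roots and $0$. Its pullbacks along the powers of $\phi$ lie in finitely many isomorphism classes. Therefore some power $\theta^j$, with $j\geq1$, fixes each character of $U^0$ occurring in $V$. These characters separate the elements of $k^\times\{K_\mu\}$, so $\theta^j=1$.

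It follows that pulling back along $\phi^j$ preserves the character, and hence the isomorphism class, of every finite-dimensional simple module. So for $z\in Z$, the elements $\phi^j(z)$ and $z$ act by the same scalar on each such module. Thus $\phi^j(z)=z$.
\end{proof}

The next lemma is known; the argument is taken from the theory of Joseph and Letzter \cite{JL}.

\begin{lemma}\label{lemideal}
Every nonzero ideal $I$ of $U$ contains a nonzero central element.
\end{lemma}

\begin{proof}
Let $U_f$ be the subalgebra of locally finite elements for the adjoint action. If $\mu\in\mathsf Q\cap2\mathsf P$ is dominant and regular, then $U_f$ contains $K_{-\mu}$, $K_{-\mu}E_i$ and $K_{-\mu}F_iK_i$ \cite{JL,VY}. Let $U'$ be generated by the $E_i$, the $F_iK_i$ and the $K_\mu$ with $\mu\in\mathsf Q\cap2\mathsf P$. Each element of $U'$ is moved into $U_f$ by some $K_{-\mu}$. Since $U$ is a finite $U'$-module and $U/I$ has smaller Gelfand--Kirillov dimension than $U$, we have $I\cap U'\neq0$. So $I\cap U_f\neq0$.

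Choose a finite-dimensional simple module $V$ of type $1$ on which $I\cap U_f$ acts nontrivially. The algebras $U_f$, $U'$ and $U$ all map onto $\End(V)$, so the ideal $I\cap U_f$ of $U_f$ does too. This map commutes with the adjoint actions, and $I\cap U_f$ is a semisimple module. Hence the identity of $V$ lifts to an invariant element of $I\cap U_f$, which is central.
\end{proof}

We now construct a chart from the universal Verma module. Let $U^-$ be generated by the $F_i$, and put $\sigma_\mu(y)=K_\mu yK_\mu^{-1}$ and $\sigma_i=\sigma_{\alpha_i}$. Recall the skew derivations $r_i$ and $r_i'$ of $U^-$ \cite[6.15, 6.17]{Ja}. They satisfy
\begin{gather}
r_i(yy')=r_i(y)y'+\sigma_i^{-1}(y)r_i(y'),\qquad
r_i'(yy')=yr_i'(y')+r_i'(y)\sigma_i^{-1}(y'),\notag\\
E_iy-yE_i=\frac{K_ir_i(y)-r_i'(y)K_i^{-1}}{q_i-q_i^{-1}}.\label{eqcomm}
\end{gather}
The algebra $U^-$ is a CGL extension. By \cite{GY}, there are weight vectors $s_1,\dots,s_N\in U^-$ generating a quantum torus $\T^-$ with $U^-\subset\T^-\subset Q(U^-)$. The weight grading and the maps $\sigma_\mu$, $r_i$, $r_i'$ extend to $\T^-$.

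\begin{lemma}\label{leminner}
There are $a_i,a_i'\in\T^-$ such that, for all $y\in\T^-$,
\[
r_i(y)=a_iy-\sigma_i^{-1}(y)a_i,\qquad r_i'(y)=a_i'\sigma_i^{-1}(y)-ya_i'.
\]
\end{lemma}

\begin{proof}
The group $\Z^N$ of monomials modulo scalars acts on the weight space $\T^-_{\alpha_i}$ by $g\cdot a=ga\,\sigma_i^{-1}(g)^{-1}$. The map $g\mapsto r_i'(g)\sigma_i^{-1}(g)^{-1}$ is a $1$-cocycle for this action. The module is the direct sum of the lines spanned by the monomials $a$ of weight $\alpha_i$. Each line is a nontrivial character, because $a\cdot a=q^{(\alpha_i,\alpha_i)}a$. So the cocycle is a coboundary, which gives $a_i'$. The case of $r_i$ is symmetric.
\end{proof}

\begin{lemma}\label{lemtheta}
There is a central weight vector $\Theta\in U^-$ such that each $F_i$ is a linear combination of elements obtained from $\Theta$ by applying the maps $r_j$ and $r_j'$.
\end{lemma}

\begin{proof}
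This is the familiar extremal quantum minor; compare \cite{Ca}. Let $v$ be a lowest weight vector of the simple module $V(\rho)$, and let $\xi$ be a nonzero functional supported on the highest weight space. Use the nondegenerate pairing of $U^-$ with $U^+$ \cite[Chapter 6]{Ja}, and let $\Theta$ correspond to the functional $x\mapsto\xi(xv)$ on $U^+$.

The algebra $U^+$ has skew derivations, again denoted $r_i$ and $r_i'$, with
\[
xF_i-F_ix=\frac{r_i(x)K_i-K_i^{-1}r_i'(x)}{q_i-q_i^{-1}}.
\]
We have $F_iv=0$ and $\xi F_i=0$, while $K_iv=q_i^{-1}v$ and $\xi K_i^{-1}=q_i^{-1}\xi$. Therefore $\xi(r_i(x)v)=\xi(r_i'(x)v)$. Up to a common scalar, these two skew derivations are adjoint to right and left multiplication by $F_i$. So $\Theta F_i=F_i\Theta$.

Similarly, left multiplication by $E_j$ is adjoint, up to a scalar, to one of the skew derivations $r_j$, $r_j'$ of $U^-$. As $\xi U^+=V(\rho)^*$, the iterated derivatives of $\Theta$ span the elements corresponding to all functionals $x\mapsto\eta(xv)$ with $\eta\in V(\rho)^*$. Since $E_iv\neq0$, these include $F_i$.
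\end{proof}

\begin{proposition}\label{propchart}
The algebra $U$ has a chart.
\end{proposition}

\begin{proof}
Let $C$ be the group algebra of $\mathsf Q$, with basis $\Lambda_\mu$, and let $C_0$ be its field of fractions. Write $\mathsf L(y)$ and $\mathsf R(y)$ for left and right multiplication by $y$. Let $\T$ be the algebra of $C$-linear operators on $\T^-\otimes C$ generated by $C$, the $\mathsf L(s_j^{\pm1})$, the $\mathsf R(s_j^{\pm1})$ and the $\sigma_\mu$.

Up to a scalar, each monomial in these generators is $\Lambda_\mu\mathsf L(s^m)$ composed with a diagonal operator $s^{m'}\mapsto q^{\zeta(m')}s^{m'}$, where $\zeta\colon\Z^N\to\Z$ is linear. By linear independence of characters, distinct triples $(\mu,m,\zeta)$ give linearly independent operators, even after restriction to $U^-\otimes C$. So $\T$ is a quantum torus, and its elements are determined by these restrictions.

On the universal Verma module $M=U^-\otimes C$, the generators of $U$ act, by \eqref{eqcomm}, as
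\begin{equation}\label{eqverma}
F_i=\mathsf L(F_i),\qquad K_\mu=\Lambda_\mu\sigma_\mu,\qquad
E_i=\frac{\Lambda_{\alpha_i}\sigma_ir_i-\Lambda_{\alpha_i}^{-1}r_i'}{q_i-q_i^{-1}}.
\end{equation}
By Lemma \ref{leminner} these operators lie in $\T$. We obtain a homomorphism $U\to\T$, which restricts to the Harish-Chandra map $Z\to C$. It is injective by Lemma \ref{lemideal}, and $C$ is finite over $Z$. Let $D'\subset Q(\T)$ be the division ring generated by $U$ and $C$. It contains the $\mathsf L(s_j)$ and the $\sigma_\mu$.

We next show that $r_i'\in D'$. Let $v_\rho$ be a highest weight vector of $V=V(\rho)$, and put $M_0=U^-\otimes C_0$. The module $V\otimes M_0$ has a filtration by Verma modules indexed by the weights $\mu$ of $V$. Their central characters are obtained from $Z\to C$ by the substitutions $\Lambda_\beta\mapsto q^{(\mu,\beta)}\Lambda_\beta$. For $\mu\neq\rho$ the central character differs from the one for $\rho$. Otherwise an automorphism of $C_0$ of infinite order would fix a subfield of finite index. Hence some $z\in Z\otimes C_0$ acts on $V\otimes M_0$ as a projection onto the submodule $M'$ generated by $v_\rho\otimes1$.

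By the formula for the coproduct on $U^-$ \cite[6.15]{Ja}, the elements of $M'$ have the form
\[
v_\rho\otimes y+\sum_iF_iv_\rho\otimes\Lambda_{\alpha_i}^{-1}r_i'(y)+\cdots\qquad(y\in M_0),
\]
where the omitted terms involve the other weight spaces of $V$. On the other hand, $z$ acts through the coproduct of $U$. So there are $z_0,z_i\in U\otimes C_0$ with
\[
z(v_\rho\otimes y)=v_\rho\otimes z_0y+\sum_iF_iv_\rho\otimes z_iy+\cdots\qquad\text{for all }y\in M_0.
\]
Since $F_iv_\rho\neq0$, comparison gives $z_i=\Lambda_{\alpha_i}^{-1}r_i'z_0$ as operators. Moreover $z_0\cdot1=1$, so $z_0\neq0$. Thus $r_i'\in D'$, and then $r_i\in D'$ by \eqref{eqverma}.

By Lemma \ref{leminner}, $D'$ contains $\mathsf R(a_i)$ and $\mathsf R(a_i')$. The same lemma now shows that the set of weight vectors $y\in U^-$ with $\mathsf R(y)\in D'$ is stable under all $r_j$ and $r_j'$. It contains $\Theta$, because $\mathsf R(\Theta)=\mathsf L(\Theta)$. By Lemma \ref{lemtheta} it contains every $F_i$. Hence $\mathsf R(s_j)\in D'$ for all $j$, and $D'=Q(\T)$.

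Finally, let $Z_0$ be the field of fractions of $Z$. By Lemma \ref{lemideal}, $Q(U)$ has center $Z_0$. As in Lemma \ref{lemchart}(1), $D'=Q(U)\otimes_{Z_0}C_0$, and this has center $C_0$. Therefore $C(\T)=\T\cap C_0=C$, and $\T$ is a chart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\phi$ be an endomorphism that is not one of the listed characters. By Lemma \ref{lempower}, some power $\phi^j$ with $j\geq1$ fixes $Z$. By Lemma \ref{lemideal} and Proposition \ref{propchart}, Theorem \ref{thmA}(a) applies to $U$. So $\phi^j$ is an automorphism, and therefore so is $\phi$.
\end{proof}

\end{document}
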